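\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Localization in speckle and Gaussian potentials]
{Anderson localization in speckle and Gaussian potentials via an effective potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

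\begin{abstract}
We consider $H=-h^2\Delta+V$ on $\RR^d$, where $V$ is a laser speckle potential $\pm|g|^2$ or a Gaussian potential. The underlying stationary Gaussian field $g$ is only required to have a H\"older continuous covariance that decays like some negative power, however small. It may be band limited or monochromatic, in which case its values on any open set determine it everywhere. We prove that, in every dimension, $H$ has pure point spectrum with exponentially decaying eigenfunctions and exhibits dynamical localization at the bottom of its spectrum. More generally, localization holds below any energy at which the wells of the effective potential $1/u$ are well separated, with high probability, at a single large scale. The localized region reaches the mean of the potential as $h\to\infty$, and the strongly subcritical percolation threshold as $h\to0$. In place of independence, the proof uses a Wegner estimate for arbitrarily many strongly dependent cubes.
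\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Anderson localization is the trapping of waves by disorder \cite{An}. Its most direct observations with matter waves were made by releasing cold atoms into a laser speckle, first in one dimension \cite{Billy} and then in three \cite{Kondov,Jend,Sem}. The potential in these experiments is, up to a sign, the intensity $|g|^2$ of a complex Gaussian field. A finite aperture makes $g$ band limited, and in three dimensions $g$ solves the Helmholtz equation. Thus the correlations of $g$ decay slowly, and $g$ is an entire function: once it is known in one small ball, no randomness is left anywhere.

This places speckle outside the mathematical theory. Multiscale analysis \cite{FS,vDK} draws its strength from the independence of distant regions. So do the results for singular disorder \cite{BK,GK,LLZ}, and the recent preprints on the spectral type in two and more dimensions \cite{O1,O2} also concern independent potentials. The lattice results for correlated potentials \cite{vDK2,AM} assume that the potential at one site remains random given its values elsewhere. Kirsch, Stollmann and Stolz \cite{KSS} allow independent impurities with tails that decay like a sufficiently high power. The closest earlier work is that of Fischer, Leschke and M\"uller \cite{FLM} and of Ueki \cite{Ueki}. They proved localization at negative energies for Gaussian potentials, under structural and decay hypotheses on the covariance that make distant regions independent or nearly so. We know of no proof of localization, at any energy, for a band limited speckle or for a monochromatic random wave.

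A different approach begins with the landscape function $u$ of Filoche and Mayboroda \cite{FM}, the solution to $Hu=1$. Arnold, David, Filoche, Jerison and Mayboroda \cite{ADFJM} showed that $1/u$ acts as an effective potential. If its wells are far apart in the associated Agmon distance, and if a spectral gap condition holds, then eigenfunctions are close to functions living in single wells. Their theorems are deterministic and concern a fixed bounded domain. They point to multiscale analysis and Wegner estimates as the likely means of going further. The effective potential has since been used to study speckle numerically \cite{Pel}, and percolation of its wells has been proposed as a predictor of the mobility edge \cite{FPDM}.

The present paper proves localization for speckle and Gaussian potentials with arbitrary power-law correlations. It also shows that, for speckle, the separation of wells in \cite{ADFJM}, checked at one scale, implies localization in all of $\RR^d$, with no hypothesis on spectral gaps.

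Section~\ref{sec:outline} states the results and describes the method. Section~\ref{sec:prelim} collects preliminary estimates. The Wegner estimate for many cubes is proved in Section~\ref{sec:wegner}, and the deterministic decay estimates in Section~\ref{sec:agmon}. They are combined in Section~\ref{sec:msa} to prove a criterion for localization. In Section~\ref{sec:verify} we verify the criterion and say what remains open.

\section{Outline of Results}\label{sec:outline}

Let $d,N\ge1$, and let $g=(g_1,\dots,g_N):\RR^d\to\RR^N$ be a centered stationary Gaussian field with $g_1\not\equiv0$. Our only assumption on the covariance $\Gamma(x)=\EE[g(x)g(0)^T]$ is that, for some $\alpha\in(0,1]$,
\begin{equation}\label{eq:cov}
\|\Gamma(x)-\Gamma(0)\|\le C|x|^{\alpha},\qquad \|\Gamma(x)\|\le C|x|^{-\alpha}.
\end{equation}
We study $H=-h^2\Delta+V$ on $L^2(\RR^d)$, where $h>0$ and $V=F(g)$ is one of
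\[
\text{(S$_+$)}\ \ V=|g|^2,\qquad \text{(S$_-$)}\ \ V=-|g|^2,\qquad \text{(G)}\ \ V=g_1 .
\]
Cases (S$_\pm$) with $N=2$ are the repulsive and attractive speckle potentials. Condition \eqref{eq:cov} holds when the spectral measure of $g$ is uniform on an interval, a disc, a spherical cap, or a sphere in dimension $d\ge2$. Almost surely, the spectrum of $H$ is $[0,\infty)$ in case (S$_+$) and $\RR$ in the other two cases (Lemma~\ref{lem:basic}).

For points of $\RR^d$, $|x|$ is the maximum norm. For $x\in\ZZ^d$ let
\[
\Lambda_L(x)=x+(-L-\tfrac12,L+\tfrac12)^d,\qquad Q_x=\Lambda_0(x),\qquad \|\psi\|_x=\|\psi\|_{L^2(Q_x)} .
\]
We write $O(L^{-\infty})$ for a quantity that is $O(L^{-q})$ for every $q$.

\begin{definition}\label{def:loc}
$H$ is \emph{localized below $\mu$} if the following hold.
\begin{enumerate}
\item Almost surely the spectrum of $H$ in $(-\infty,\mu]$ is pure point.
\item There is a constant $m>0$ such that, almost surely, every eigenfunction $\psi$ with eigenvalue at most $\mu$ satisfies $\|\psi\|_x\le C_\psi e^{-m|x|}$.
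\item For every bounded interval $I\subset(-\infty,\mu]$,
\[
\EE\,\sup_{t\in\RR}\|\one_{Q_x}e^{-itH}\one_I(H)\one_{Q_y}\|=O(|x-y|^{-\infty}).
\]
\end{enumerate}
\end{definition}

\begin{center}{\bf Localization for every covariance}\end{center}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:cov}. In each of the three cases, for every $d\ge1$ and $h>0$, there is $\mu$ such that $H$ is localized below $\mu$. In case {\rm(S$_+$)} one can take $\mu>0$.
\end{theorem}

The next theorem goes beyond the extreme tail of the spectrum. Let $E_*$ be the supremum of the energies $E$ such that the probability that a connected component of $\{V\le E\}$ meets both $\overline{Q_0}$ and $\RR^d\setminus\Lambda_R(0)$ is $O(R^{-\infty})$. This is the strongly subcritical percolation threshold of the classically allowed region. For instance, for the planar Bargmann--Fock field in case (G) it equals the percolation threshold $0$ \cite{RV}.

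\begin{theorem}\label{thm:limits}
Assume \eqref{eq:cov}.
\begin{enumerate}
\item[(a)] If $\mu<\EE V(0)$, then $H$ is localized below $\mu$ for all large $h$.
\item[(b)] If $\mu<E_*$, and also $\mu<0$ in cases {\rm(S$_-$)} and {\rm(G)}, then $H$ is localized below $\mu$ for all small $h$.
\end{enumerate}
\end{theorem}

Part (a) is the regime of weak disorder, and $\EE V(0)$ is the bottom of the spectrum of the averaged operator. Part (b) is one direction of the classical picture of the mobility edge as a percolation threshold \cite{ZS}.

\begin{center}{\bf A criterion at one scale}\end{center}

Both theorems follow from a criterion asking for a single barrier around the center of a cube.

\begin{definition}\label{def:shield}
Let $S=(\log L)^3$. A continuous potential $V$ \emph{shields} $\Lambda_L(x)$ at energy $\mu$ with \emph{margin} $t$ if there is a Lipschitz function $f:\RR^d\to[0,S]$ such that $f=0$ on $Q_x$, $f=S$ outside $\Lambda_{L-1}(x)$, $h|\nabla f|\le L^2$, and
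\begin{equation}\label{eq:shield}
\int h^2|\nabla\vp|^2+(V-\mu)\vp^2\ \ge\ \int\big(h^2|\nabla f|^2+t\big)\vp^2
\end{equation}
for all $\vp\in W^{1,2}(\RR^d)$ vanishing outside $\{0<f<S\}$.
\end{definition}

Changing $V$ by at most $s$ in the supremum norm lowers the margin by at most $s$. In particular, shielding with a margin larger than a given number is an open condition. Set
\[
T=(2+\mu_+)(h+h^{-1}).
\]

\begin{theorem}\label{thm:criterion}
There are constants $p$ and $M\ge2$, depending only on $d$ and the law of $g$, with the following property. Let $L_0\ge T^M$ be an integer, and in cases {\rm(S$_-$)} and {\rm(G)} assume $\mu\le-1/L_0$. Suppose that, with probability at least $1-L_0^{-p}$, $V$ shields $\Lambda_{L_0}(0)$ at energy $\mu$ with a margin larger than $3/L_0$. Then $H$ is localized below $\mu$.
\end{theorem}

In case (S$_+$) the barrier can be read off from the landscape. Let $u$ solve $Hu=1$ in $\Lambda=\Lambda_L(0)$ with Neumann boundary conditions. Put $\mu'=\mu+4/L$, and let $\rho$ be the Agmon distance on $\overline\Lambda$ with length element $h^{-1}(1/u-\mu')_+^{1/2}\,ds$. Say that \emph{the wells are separated} if
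\[
\{1/u\le\mu'\}\cup\overline{Q_0}\cup\big(\overline\Lambda\setminus\Lambda_{L-1}(0)\big)=W_{\rm in}\cup W_{\rm out},
\]
where $W_{\rm in}\supset\overline{Q_0}$, $W_{\rm out}\supset\overline\Lambda\setminus\Lambda_{L-1}(0)$, and $\rho(W_{\rm in},W_{\rm out})\ge(\log L)^3$. This last distance plays the role of the separation $\bar S$ in \cite{ADFJM}.

\begin{corollary}\label{cor:landscape}
In case {\rm(S$_+$)}, suppose that for one integer $L\ge T^M$ the wells are separated on an event of probability at least $1-L^{-p-1}$. Then $H$ is localized below $\mu$.
\end{corollary}

\begin{center}{\bf The method}\end{center}

Multiscale analysis needs to know that several distant cubes are unlikely to be resonant at the same energy. Resonance is decided at a precision far finer than the correlation between the cubes, so approximating the field by independent pieces does not give this information. We proceed differently. To each cube we attach one radial coordinate, which approximately multiplies $g$ by a constant on that cube and has little effect on the others. The eigenvalues of the cubes then depend on these coordinates in a diagonally dominant way. This confines simultaneous resonances to a set of small diameter, at arbitrarily fine precision and uniformly in the number of cubes. We then unfold the entire multiscale induction into a tree and apply the estimate once, to one generation of the tree.

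Several ingredients have antecedents. Radial vector fields were used for Wegner estimates by Klopp \cite{Kl}, Hislop and Klopp \cite{HK}, and Ueki \cite{Ueki}. Stollmann \cite{St} bounded the probability of a resonance by monotonicity alone. Wegner estimates for two dependent volumes occur in multiparticle localization \cite{CS}. Unfolding a renormalization into a tree is a standard device in strongly correlated percolation \cite{Sz}. The deterministic induction and the final passage to localization follow the pattern of \cite{vDK,DS}.

\section{Main Assumptions and Preliminary Estimates}\label{sec:prelim}

We assume \eqref{eq:cov} throughout. In Sections~\ref{sec:prelim}--\ref{sec:msa}, the constants $C,c$ and the meaning of ``$L$ large'' depend only on $d$ and the law of $g$, unless we say otherwise. Solutions of $H\psi=E\psi$ are taken to be real.

We use Dudley's entropy bound and the Borell--TIS inequality \cite[Theorems 1.3.3 and 2.1.1]{AT}. The latter says that the supremum of a bounded centered Gaussian process with variances at most $\sigma^2$ exceeds its mean by $t$ with probability at most $e^{-t^2/2\sigma^2}$. Since $\EE|g(x)-g(y)|^2\le C|x-y|^\alpha$, the field has a locally H\"older continuous version, and
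\begin{equation}\label{eq:holder}
\PP\big(\|g\|_{C^{\alpha/3}(\Lambda_1(0))}>t\big)\le Ce^{-ct^2}.
\end{equation}
In particular, $V$ almost surely grows at most logarithmically, and $H$ is essentially self-adjoint on $C_0^\infty(\RR^d)$ by the Faris--Lavine theorem.

\begin{lemma}\label{lem:basic}
Almost surely, the spectrum of $H$ is $[0,\infty)$ in case {\rm(S$_+$)} and $\RR$ otherwise. For a bounded interval $I$, the traces $t_x=\tr(\one_{Q_x}\one_I(H)\one_{Q_x})$ have finite moments of all orders. Almost surely, for spectrally almost every $E$ there is a nonzero solution of $H\psi=E\psi$ with $\|\psi\|_x$ polynomially bounded.
\end{lemma}

\begin{proof}
The field is ergodic because $\Gamma\to0$ at infinity. For each $s\in\RR$ the function $s\Gamma(\cdot)e_1$ is in its Cameron--Martin space, hence in the support of its law. By Weyl's criterion the spectrum of $-h^2\Delta+F(s\Gamma e_1)$ is almost surely contained in that of $H$. For $s=0$ this is $[0,\infty)$. In cases (S$_-$) and (G) the bottom of this spectrum is continuous in $s$ and tends to $-\infty$ as $s\to-\infty$. This proves the first assertion.

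If $\psi$ is in the range of $\one_I(H)$, the functions $\psi_j=H^j\psi$ satisfy $\|\psi_j\|\le C_I^j\|\psi\|$ and $-h^2\Delta\psi_j=\psi_{j+1}-V\psi_j$. Finitely many applications of interior $L^q$ estimates give
\[
\sup_{Q_x}|\psi|\le C_{I,h}\Big(1+\sup_{\Lambda_1(x)}|V|\Big)^C\|\psi\| .
\]
So $t_x$ is at most the square of the constant multiplying $\|\psi\|$, and \eqref{eq:holder} bounds its moments. It follows that $(1+|x|)^{-d}\one_I(H)$ is almost surely Hilbert--Schmidt. The last assertion is then the standard expansion in generalized eigenfunctions \cite{PSW}.
\end{proof}

The next lemma says that $g$ is rarely small on a set of appreciable measure.

\begin{lemma}\label{lem:small}
For every $n\ge1$ there is $C_n$ such that, for $\eps,\delta\in(0,1)$,
\[
\PP\big(|\{x\in Q_0:|g_1(x)|\le\eps\}|\ge\delta\big)\le C_n\delta^{-C_n}\eps^n .
\]
\end{lemma}

\begin{proof}
The spectral measure $\sigma$ of $g_1$ has no atoms, since its Fourier transform tends to zero. The covariance matrix of $g_1(x_1),\dots,g_1(x_n)$ has determinant
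\[
D(x_1,\dots,x_n)=\frac1{n!}\int\big|\det(e^{ix_j\cdot\xi_k})_{j,k}\big|^2\,d\sigma(\xi_1)\cdots d\sigma(\xi_n).
\]
Restricting $\sigma$ to a ball of positive measure gives a real analytic function $D_0$ with $0\le D_0\le D$. It is not identically zero, because exponentials with distinct frequencies are linearly independent. By the sublevel estimate for analytic functions, $|\{D<t\}\cap Q_0^n|\le C't^\theta$ for all $t>0$, with $C',\theta>0$ depending on $n$.

Choose $t$ so that $C't^\theta=\delta^n/2$. On the event in the lemma, the $n$-tuples in $Q_0^n$ with $D\ge t$ and $\max_j|g_1(x_j)|\le\eps$ have measure at least $\delta^n/2$. A fixed tuple with $D\ge t$ has the second property with probability at most $\eps^nt^{-1/2}$. Markov's inequality finishes the proof.
\end{proof}

We next describe the field on a cube by finitely many well conditioned coordinates.

\begin{lemma}\label{lem:modes}
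There is $b\ge1$ such that, for $L$ large, each cube $\Lambda=\Lambda_L(x)$ carries a standard Gaussian vector $Y\in\RR^n$, $1\le n\le L^b$, with the following properties. Each coordinate of $Y$ is a linear combination of values of the components of $g$ in $\Lambda$, with coefficients whose absolute values sum to at most $L^b$. The field
\[
\hat g(y)=\EE[g(y)\mid Y]=\Phi(y)Y,\qquad \Phi(y)=\EE[g(y)Y^T],
\]
satisfies $\|\Phi(y)\|\le C$ and $\EE|g(y)-\hat g(y)|^2\le L^{-12}$ for $y\in\Lambda$.
\end{lemma}

\begin{proof}
Take an $L^{-14/\alpha}$-net of $\Lambda$ with at most $L^C$ points, and let $Z$ be the vector of values of $g$ on the net. Let $v_k$ be orthonormal eigenvectors of $\Cov(Z)$ with eigenvalues $\gamma_k$. The coordinates of $Y$ are the variables $\gamma_k^{-1/2}v_k\cdot Z$ for which $\gamma_k\ge L^{-14}$. Each coordinate of $Z-\EE[Z\mid Y]$ has variance at most $L^{-14}$. Moving off the net costs at most $CL^{-14}$ in mean square, by \eqref{eq:cov} and because subtracting a conditional expectation is a contraction. The bound on $\Phi$ is Bessel's inequality.
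\end{proof}

We make the same choice in all translates of a cube.

\section{A Wegner estimate for many cubes}\label{sec:wegner}

From here to the end of Section~\ref{sec:msa} we assume the hypotheses of Theorem~\ref{thm:criterion}. Set $B=4b+13$, choose an integer $a\ge2$ with $a\alpha\ge B+1$, and put
\[
\beta=a+2,\qquad J=4\beta,\qquad p=240\,d\beta .
\]
The constant $M$ is chosen last, as large as needed. Since $L_0\ge T^M\ge4^M$, this makes $L_0$ large, and also $L_0^{-1}\le h\le L_0$ and $\mu\le L_0$. The scales are
\[
L_{k+1}=L_k^\beta,\qquad D_k=L_k^a,
\]
and a \emph{cube of level $k$} is a cube $\Lambda_{L_k}(x)$ with $x\in\ZZ^d$. Let
\[
\eps_L=e^{-(\log L)^2},\qquad \delta_0=(c_0T^{-2})^d .
\]
Here $c_0\in(0,1)$ is so small that
\begin{equation}\label{eq:sobolev}
\int_A\psi^2\le\frac1{2T^2}\int_{Q_0}\big(|\nabla\psi|^2+\psi^2\big)\qquad\text{if } A\subset Q_0,\ |A|\le\delta_0 .
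\end{equation}
This is possible by H\"older's inequality and the embedding of $W^{1,2}(Q_0)$ in $L^{2d/(d-1)}(Q_0)$.

\begin{definition}\label{def:types}
Let $\Lambda=\Lambda_L(x)$ be a cube of level $k$, with $Y$ and $\hat g$ as in Lemma~\ref{lem:modes}. It is \emph{rough} if $\sup_\Lambda|g-\hat g|>L^{-4}$. It is \emph{degenerate} if at least one of the following holds:
\begin{enumerate}
\item $|Y|>L^b$ or $\sup_\Lambda|\hat g|>L$;
\item we are in case (S$_+$), and $|\{|\hat g|\le2/L\}\cap Q_y|>\delta_0$ for some $Q_y\subset\Lambda$;
\item $k=0$, and $F(\hat g)$ does not shield $\Lambda$ at energy $\mu$ with a margin larger than $2/L$.
\end{enumerate}
It is \emph{tame} if it is neither rough nor degenerate. It is \emph{$E$-resonant} if, for some integer $1\le r\le L$, the Dirichlet operator $H_{\Lambda_r(x)}$ has an eigenvalue within $\eps_L$ of $E$.
\end{definition}

Degeneracy depends only on $Y$. On a tame cube
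\begin{equation}\label{eq:tame}
|g|\le2L,\qquad |V|\le4L^2,\qquad |V-F(\hat g)|\le1/L .
\end{equation}
We call a family $\Lambda^1,\dots,\Lambda^m$ of cubes of the same size $L$ \emph{separated} if
\begin{equation}\label{eq:separated}
\sum_{j\ne i}\dist(\Lambda^i,\Lambda^j)^{-\alpha}\le L^{-B}\qquad\text{for every } i .
\end{equation}
There is no restriction on $m$.

\begin{proposition}\label{prop:wegner}
There are numbers $p_k\ge p/4$, possibly depending on $h$, $\mu$ and $L_0$, with $p_k\to\infty$, such that for every separated family of $m$ cubes of level $k$, each of the following events has probability at most $L_k^{-p_km}$:
\begin{enumerate}
\item[(a)] all the cubes are rough;
\item[(b)] all the cubes are degenerate;
\item[(c)] $m\ge2$, all the cubes are tame, and for some $E\le\mu$ they are all $E$-resonant.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $L=L_k$, $\eps=\eps_L$, and let $Y^i,\Phi^i,\hat g^i$ belong to $\Lambda^i$. Put
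\[
\delta=L^{-b-12}.
\]
By \eqref{eq:cov}, \eqref{eq:separated} and Lemma~\ref{lem:modes}, the vector $\mathbf Y=(Y^1,\dots,Y^m)$ has covariance $I+\Theta$, where the diagonal blocks of $\Theta$ vanish, and
\begin{equation}\label{eq:blocks}
\sum_{j}\|\Theta_{ij}\|\le\delta,\qquad \sum_{j\ne i}\|\Cov(g(x),Y^j)\|\le\delta\quad(x\in\Lambda^i).
\end{equation}
Indeed, each term is at most $CL^{3b}\dist(\Lambda^i,\Lambda^j)^{-\alpha}$.

\smallskip
\emph{Rough cubes.} Let $\zeta^i=g-\hat g^i$ on $\Lambda^i$. Each component of $\zeta^i(x)$ is a combination of values of $g$ in $\Lambda^i$ with coefficients of total size at most $CL^{3b/2}$. So the covariances of $\zeta^i$ with the other $\zeta^j$, at arbitrary points, also sum to at most $\delta$. The variable $\Sigma=\sum_i\sup|\zeta^i|$ is the supremum of the Gaussian process $\sum_ie_i\cdot\zeta^i(x_i)$, indexed by points $x_i\in\Lambda^i$ and unit vectors $e_i$. The variances of this process are at most $2mL^{-12}$.

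We have $\EE|\zeta^i(x)|^2\le L^{-12}$ and $\EE|\zeta^i(x)-\zeta^i(y)|^2\le C|x-y|^\alpha$. Dudley's bound therefore gives $\EE\Sigma\le CmL^{-6}\sqrt{\log L}$. By the Borell--TIS inequality,
\[
\PP(\text{all rough})\le\PP(\Sigma>mL^{-4})\le e^{-cmL^4}\le e^{-mL}.
\]

\smallskip
\emph{A change of measure.} Write
\[
g=g^\perp+\sum_j\Psi_jY^j,\qquad (\Psi_1(x),\dots,\Psi_m(x))=\Cov(g(x),\mathbf Y)(I+\Theta)^{-1},
\]
so that $g^\perp$ is independent of $\mathbf Y$. Expanding $(I+\Theta)^{-1}$ in a Neumann series and using \eqref{eq:blocks}, we obtain
\begin{equation}\label{eq:dominant}
\|\Psi_i(x)-\Phi^i(x)\|+\sum_{j\ne i}\|\Psi_j(x)\|\le C\delta\qquad(x\in\Lambda^i).
\end{equation}
Let $\QQ$ be the law under which $g^\perp,Y^1,\dots,Y^m$ are independent and have their original marginals. A Gaussian integration gives
\[
\int\Big(\frac{d\PP}{d\QQ}\Big)^2d\QQ=\det(I-\Theta^2)^{-1/2}\le e^{mL^b\delta^2}\le2^m .
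\]
Hence, for every event $A$,
\begin{equation}\label{eq:PQ}
\PP(A)\le2^{m/2}\,\QQ(A)^{1/2}.
\end{equation}

\smallskip
\emph{Degenerate cubes.} By \eqref{eq:PQ}, event (b) has probability at most $(2\pi_k)^{m/2}$, where $\pi_k$ is the probability that one cube of level $k$ is degenerate. By the estimate for a single rough cube and \eqref{eq:holder}, outside an event of probability $Ce^{-L}$ the cube is not rough, $|Y|\le L^b$, and $\sup|g|\le L-1$. Alternative (1) of Definition~\ref{def:types} is then excluded.

Alternative (2) then implies the same statement with $\{|g_1|\le3/L\}$ in place of $\{|\hat g|\le 2/L\}$. By Lemma~\ref{lem:small}, this has probability at most $C_n(3L)^d\delta_0^{-C_n}(3/L)^n$. Taking $n=p+d+2$ and then $M$ large makes this at most $L^{-p-1}$. Letting $n$ be arbitrary shows that it is $O(L_k^{-\infty})$ as $k\to\infty$.

Alternative (3) then implies that the shielding event in Theorem~\ref{thm:criterion} fails. Altogether $\pi_k\le2L_k^{-p}$ and $\pi_k=O(L_k^{-\infty})$, which gives the bound for (b).

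\smallskip
\emph{Resonant cubes.} Work under $\QQ$. Write $Y^i=r_i\theta_i$ with $r_i=|Y^i|$, and condition on $g^\perp$ and all the $\theta_i$. The radii $r_i$ are independent, with chi densities bounded by $1$.

On event (c) we have $\mathbf r=(r_i)\in[0,L^b]^m$ and, by \eqref{eq:tame}, $E\in[-5L^2,\mu]$. Make the following choices:
\begin{itemize}
\item a point $E'$ of an $\eps$-net of $[-5L^2,\mu]$;
\item a cell of side $L^{-7}$ in a partition covering $[0,L^b]^m$;
\item for each $i$, a concentric subcube of $\Lambda^i$ and the index of one of its Dirichlet eigenvalues.
\end{itemize}
Only indices up to $L^C$ can be resonant, because $V\ge-4L^2$, $h\ge1/L$ and $\mu\le L$. So there are at most $\eps^{-1}L^{Cm}$ choices. For one choice, let $\mathcal R$ be the set of $\mathbf r$ in the cell for which every cube is tame and every selected eigenvalue is within $2\eps$ of $E'$. These sets cover event (c). We claim that
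\begin{equation}\label{eq:diam}
\max_i|r_i'-r_i|\le16L^{b+2}\eps\qquad\text{for all }\mathbf r,\mathbf r'\in\mathcal R .
\end{equation}

Let $i$ attain the maximum, with $t=r_i'-r_i>0$, say. Let $g,V$ and $g',V'$ be the fields and potentials corresponding to $\mathbf r$ and $\mathbf r'$. First note that $r_i\ge c/L$. In case (S$_+$) this holds because $|\hat g^i|\le Cr_i$ and $|\hat g^i|>2/L$ somewhere. In the other cases there is an eigenvalue below $-1/(2L)$, so $|g|\ge1/(2L)$ somewhere in $\Lambda^i$, and the cube is not rough. Thus $\tau=t/r_i\le CL^{-6}$. By \eqref{eq:dominant}, on $\Lambda^i$,
\[
g'-g=t\,\Phi^i\theta_i+O(\delta t)=\tau\hat g^i+O(\delta\tau L^b)=\tau g+O(\tau L^{-4}).
\]
The function $F$ is homogeneous of degree $\kappa\in\{1,2\}$, so
\begin{equation}\label{eq:scaling}
V'=(1+\tau)^\kappa V+O(\tau L^{-3})\qquad\text{on }\Lambda^i .
\end{equation}

For $1\le s\le(1+\tau)^\kappa$, let $\lambda(s)$ be the eigenvalue of $-h^2\Delta+sV$ with the selected index in the selected subcube of $\Lambda^i$. It is Lipschitz and piecewise analytic, and $\lambda'(s)=\int V\psi^2$ for a normalized eigenfunction $\psi$ with this eigenvalue. Since $|\lambda'|\le4L^2$, we have $\lambda(s)\le\mu+1/(2L)$ throughout.

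In case (S$_+$), $\int|\nabla\psi|^2+\psi^2\le1+(1+\mu_+)h^{-2}\le T^2$. Moreover $|g|\ge1/L$ outside a subset of measure at most $\delta_0$ of each unit cube. By \eqref{eq:sobolev}, at least half the mass of $\psi$ lies where $V\ge L^{-2}$, so $\lambda'(s)\ge L^{-2}/2$. In the other two cases $s\lambda'(s)\le\lambda(s)\le-1/(2L)$, so $\lambda'(s)\le-L^{-2}/2$.

In all cases, \eqref{eq:scaling} and the min-max principle show that the selected eigenvalues for $V$ and $V'$ differ by at least
\[
\tfrac12\tau L^{-2}-C\tau L^{-3}\ge\tfrac14\tau L^{-2}.
\]
They also differ by at most $4\eps$. Since $t\le\tau L^b$, this proves \eqref{eq:diam}.

Therefore $\mathcal R$ has conditional probability at most $(L^C\eps)^m$. Summing over the choices gives $\QQ(\text{(c)})\le L^{Cm}\eps^{m-1}$. For $m\ge2$, \eqref{eq:PQ} yields
\[
\PP(\text{(c)})\le L^{Cm}\eps^{m/4}\le L^{-m(\log L)/5}.\qedhere
\]
\end{proof}

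\section{Agmon estimates and regular cubes}\label{sec:agmon}

This section is deterministic. Fix $E\le\mu$. If $\psi\in W^{1,2}(\Lambda)$ solves $H\psi=E\psi$ in $\Lambda$, and $w$ is Lipschitz with compact support in $\Lambda$, then testing with $w^2\psi$ gives Agmon's identity \cite{Ag}:
\begin{equation}\label{eq:agmon}
\int h^2|\nabla(w\psi)|^2+(V-E)w^2\psi^2=h^2\int|\nabla w|^2\psi^2 .
\end{equation}
On a tame cube of size $L$ we have $E-V\le5L^2$, and hence
\begin{equation}\label{eq:cacc}
h^2\|\nabla(w\psi)\|^2\le h^2\|\psi\nabla w\|^2+5L^2\|w\psi\|^2 .
\end{equation}

\begin{definition}\label{def:bad}
A cube is \emph{$E$-terminal} if it is rough, degenerate, or $E$-resonant. A cube of level $0$ is \emph{$E$-bad} if it is $E$-terminal. A cube of level $k+1$ is \emph{$E$-bad} if it is $E$-terminal, or if it contains $J$ cubes of level $k$ that are $E$-bad and whose centers are pairwise at least $D_k$ apart. Otherwise it is \emph{$E$-good}.
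\end{definition}

Let $m_0=1/L_0$ and $m_{k+1}=m_k(1-1/L_k)$, so that $m_k\ge1/(2L_0)$ for all $k$.

\begin{proposition}\label{prop:regular}
If $\Lambda=\Lambda_{L_k}(x)$ is $E$-good, then every solution $\psi\in W^{1,2}(\Lambda)$ of $H\psi=E\psi$ in $\Lambda$ satisfies
\begin{equation}\label{eq:regular}
\|\psi\|_x\le e^{-m_kL_k}\max_{|y-x|\le L_k}\|\psi\|_y .
\end{equation}
\end{proposition}

\begin{proof}
We may assume $x=0$. Norms without subscripts are those of $L^2(\Lambda)$.

\smallskip
\emph{Level $0$.} Write $L=L_0$. By \eqref{eq:tame}, $V$ shields $\Lambda$ with margin $1/L$. Take $f$ as in Definition~\ref{def:shield}, and let $w=e^{\min(f,S-f)}-1$. Then $|\nabla w|=(w+1)|\nabla f|$ almost everywhere. Combining \eqref{eq:shield} for $\vp=w\psi$ with \eqref{eq:agmon} gives
\[
L^{-1}\|w\psi\|^2\le\int h^2|\nabla f|^2(2w+1)\psi^2\le L^4\big(2\|w\psi\|\,\|\psi\|+\|\psi\|^2\big).
\]
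So $\|w\psi\|\le3L^5\|\psi\|$, and \eqref{eq:cacc} gives $h\|\nabla(w\psi)\|\le L^C\|\psi\|$. On the middle part $Z=\{S/2-1<f<S/2\}$ of the barrier we have $w\ge e^{S/2}/4$. Therefore
\begin{equation}\label{eq:middle}
\|\psi\|_{L^2(Z)}+h\|\nabla\psi\|_{L^2(Z)}\le L^Ce^{-S/2}\|\psi\| .
\end{equation}

Let $\zeta\in W^{1,2}_0(\Lambda)$ solve $(H-E)\zeta=\psi\one_{Q_0}$. Since $\Lambda$ is not resonant, $\|\zeta\|\le\eps_L^{-1}\|\psi\|_0$. Testing the equation with $\zeta$ gives $h\|\nabla\zeta\|\le3L\eps_L^{-1}\|\psi\|_0$. Now let $\chi=\min(1,(S/2-f)_+)$. Test the equation for $\zeta$ with $\chi\psi$ and the equation for $\psi$ with $\chi\zeta$, and subtract:
\[
\|\psi\|_0^2=h^2\int_Z\nabla\chi\cdot(\psi\nabla\zeta-\zeta\nabla\psi).
\]
Using $h|\nabla\chi|\le L^2$ and \eqref{eq:middle}, we get $\|\psi\|_0\le L^C\eps_L^{-1}e^{-S/2}\|\psi\|$. Because $S=(\log L)^3$ and $m_0L_0=1$, this implies \eqref{eq:regular}.

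\smallskip
\emph{From level $k$ to level $k+1$.} Write $\ell=L_k$, $D=D_k$, $m=m_k$, $L=L_{k+1}$, and
\[
U(r)=\max_{|y|\le r}\|\psi\|_y .
\]
For an integer $2\le r\le L-1$, take a smooth cutoff $\chi$ that equals $1$ on $\Lambda_{r-1}(0)$ and is supported in $\Lambda_r(0)$. Since $\Lambda$ is not resonant, $\|\chi\psi\|\le\eps_L^{-1}\|[H,\chi]\psi\|$. Estimating the commutator by \eqref{eq:cacc}, we find
\begin{equation}\label{eq:sphere}
U(r)\le\eps_L^{-2}\max_{r-1\le|y|\le r+1}\|\psi\|_y .
\end{equation}
Note that $m(D-1)\ge\ell/4$, whereas $\log\eps_L^{-2}=2\beta^2(\log\ell)^2$. Thus
\begin{equation}\label{eq:absorb}
\eps_L^{-2}<e^{m(D-1)} .
\end{equation}

Take a maximal family of bad cubes of level $k$ in $\Lambda$ whose centers $z$ are pairwise at least $D$ apart. It has fewer than $J$ members. Remove the intervals $[\,|z|-D,|z|+D\,]$ from the integers in $[0,L-\ell]$. There remain at most $J$ intervals $[r_1,r_2]$, of total length at least $L-\ell-3JD$, with gaps larger than $\ell$ between them. If $|y|$ lies in one of them, then $\Lambda_\ell(y)$ is good.

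Consider such an interval with $r_2-r_1\ge3D$, and put $r=r_1+D$. Starting from a point $y$ with $r-1\le|y|\le r+1$, apply \eqref{eq:regular} at level $k$ repeatedly, for as long as the norm of the current point stays in $[r_1,r_2]$. Each step moves the point by at most $\ell$ and gains a factor $e^{-m\ell}$. If the process never stops, then $\|\psi\|_y=0$. Otherwise it exits inward or outward, so that
\[
\|\psi\|_y\le\max\big(e^{-m(D-1)}U(r),\ e^{-m(r_2-r-1)}U(r_2+\ell)\big).
\]
Insert this in \eqref{eq:sphere}. By \eqref{eq:absorb} the first term can be absorbed on the left, and we obtain
\[
U(r_1)\le e^{-m(r_2-r_1-3D)}U(r_2+\ell).
\]
This also holds trivially when $r_2-r_1<3D$. Chaining these inequalities gives $U(0)\le e^{-m(L-7JD)}U(L)$. Finally $7JD\le\ell D=L/\ell$, which proves \eqref{eq:regular} at level $k+1$.
\end{proof}

\section{From one scale to localization}\label{sec:msa}

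Without independence we cannot bound the probability of a bad cube in terms of the corresponding probability at the previous level. We instead trace badness back to its causes. Events defined by the existence of an energy may be measured with outer probability.

\begin{lemma}\label{lem:tree}
Fix a cube of level $k+1$. Let $A_k$ be the event that, for some $E\le\mu$, it contains $J$ cubes of level $k$ that are $E$-bad and have centers pairwise at least $D_k$ apart. Then $\PP(A_k)=O(L_{k+1}^{-\infty})$ as $k\to\infty$.
\end{lemma}

\begin{proof}
On $A_k$, fix such an $E$, and call the $J$ cubes generation $k$. Suppose generation $l$ has been defined and consists of $n_l$ bad cubes of level $l$. If at least half of them are terminal, stop. Otherwise, choose in each nonterminal cube $J$ bad cubes of level $l-1$ as in Definition~\ref{def:bad}, and let these form generation $l-1$. Bad cubes of level $0$ are terminal, so we stop at some level $j\ge0$. Put $n=n_j$. Before stopping we have $n_{l-1}\ge Jn_l/2=2\beta n_l$. Hence
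\begin{equation}\label{eq:generations}
n\ge2(2\beta)^{k+1-j},\qquad n_l\le\bar n_l:=n(2\beta)^{j-l}\quad(j\le l\le k).
\end{equation}

Generation $j$ is separated. Indeed, if the last common ancestor of two of its cubes has level $l+1$, then their distance is at least $D_l/2$. For a given cube and a given $l$ there are at most $J^{l+1-j}$ such partners. So the sum in \eqref{eq:separated} is at most
\[
\sum_{l\ge j}2J^{l+1-j}L_l^{-a\alpha}\le4JL_j^{-B-1}\le L_j^{-B}.
\]

Next we count the possible trees, given $j$ and $n$. There are at most $2^{\bar n_l}$ values of $n_l$, at most $2^{\bar n_l}$ ways to select the parents of generation $l$, and at most $(3L_{l+1})^{d\bar n_l}$ ways to position its cubes. Since $L_{l+1}=L_j^{\beta^{l+1-j}}$, the number of trees is at most
\[
\prod_{l=j}^kL_{l+1}^{2d\bar n_l}\le L_j^{4d\beta n}.
\]
At least $n/2$ cubes of generation $j$ are terminal. So a subfamily of at least $n/6\ge2$ cubes satisfies one of (a), (b), (c) in Proposition~\ref{prop:wegner}. There are at most $3\cdot2^n$ choices of the subfamily and the alternative. Using $p_j\ge60\,d\beta$, we see that the outcome $(j,n)$ has probability at most
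\[
L_j^{5d\beta n-p_jn/6}\le L_j^{-p_jn/12}.
\]
Summing over the values of $n$ allowed by \eqref{eq:generations}, and then over $j$, gives
\[
\PP(A_k)\le2\sum_{j=0}^kL_{k+1}^{-p_j2^{k+1-j}/6}.
\]
Since $p_j\ge p/4$ and $p_j\to\infty$, the smallest of the numbers $p_j2^{k+1-j}$ tends to infinity with $k$.
\end{proof}

\begin{corollary}\label{cor:two}
Uniformly over $x,y\in\ZZ^d$ with $|x-y|\ge D_k$,
\[
\PP\big(\Lambda_{L_k}(x)\text{ and }\Lambda_{L_k}(y)\text{ are both $E$-bad for some }E\le\mu\big)=O(L_k^{-\infty}).
\]
\end{corollary}

\begin{proof}
The two cubes form a separated family. If both are $E$-bad, then one of them is not tame, or both are tame and $E$-resonant, or $A_{k-1}$ occurs in one of them. Apply Proposition~\ref{prop:wegner} and Lemma~\ref{lem:tree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
The number $D_{k+1}$ is a fixed power of $L_k$. So Corollary~\ref{cor:two} and the Borel--Cantelli lemma show that the following holds almost surely for every $x\in\ZZ^d$ and all large $k$. If $E\le\mu$ and $\Lambda_{L_k}(x)$ is $E$-bad, then $\Lambda_{L_k}(y)$ is $E$-good whenever $D_k\le|y-x|\le3D_{k+1}$.

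Let $\psi$ be a nonzero, polynomially bounded solution of $H\psi=E\psi$ with $E\le\mu$, and choose $x$ with $\|\psi\|_x>0$. For large $k$, \eqref{eq:regular} fails at $x$, so $\Lambda_{L_k}(x)$ is $E$-bad. If $2D_k\le|y-x|\le2D_{k+1}$, we can therefore iterate \eqref{eq:regular} $\lfloor|y-x|/(2L_k)\rfloor$ times, starting from $y$. This gives
\[
\|\psi\|_y\le C_\psi(1+|y|)^{C_\psi}e^{-m_k(|y-x|/2-L_k)}.
\]
Hence $\|\psi\|_y\le e^{-|y|/(5L_0)}$ for all large $y$, which proves (2) of Definition~\ref{def:loc}. By Lemma~\ref{lem:basic}, spectrally almost every $E\le\mu$ is thus an eigenvalue. There are only countably many eigenvalues, so (1) follows.

For (3), let $\psi_n$ be an orthonormal basis of the range of $\one_I(H)$ consisting of real eigenfunctions. The supremum in (3) is at most
\[
G=\sum_n\|\psi_n\|_x\|\psi_n\|_y\le(t_xt_y)^{1/2}.
\]
Choose $k$ with $D_k\le|x-y|<D_{k+1}$. Outside the event in Corollary~\ref{cor:two}, each $\psi_n$ satisfies \eqref{eq:regular} at $x$ or at $y$. In that case $G\le e^{-m_kL_k}\sum_zt_z$, where $z$ runs over the lattice points of the two cubes. On the exceptional event we use the Cauchy--Schwarz inequality and the moments of $t_x$. Thus $\EE G=O(L_k^{-\infty})=O(|x-y|^{-\infty})$.
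\end{proof}

\section{Verifying the criterion}\label{sec:verify}

In this section $S=(\log L)^3$, distances to sets are Euclidean, and
\[
f_0=\min\big(S,\ 4S\dist(\cdot,Q_0)/L\big),\qquad\text{so that}\quad h|\nabla f_0|\le4hS/L .
\]
In each proof we apply Theorem~\ref{thm:criterion} with $L_0=L$.

\begin{proof}[Proof of Corollary~\ref{cor:landscape}]
By \cite[Proposition 3.2 and Lemma 4.1]{ADFJM}, the landscape function is continuous, $0<1/u\le\sup_\Lambda V$, and
\[
\int_\Lambda h^2|\nabla\vp|^2+V\vp^2\ge\int_\Lambda\frac{\vp^2}{u}\qquad\text{for }\vp\in W^{1,2}(\Lambda).
\]
Suppose that the wells are separated and that $V\le L^3$ on $\Lambda$. By \eqref{eq:holder}, this has probability at least $1-L^{-p}$. Let $f=\min(S,\rho(\cdot,W_{\rm in}))$, extended by $S$ outside $\Lambda$. Then $h^2|\nabla f|^2\le(1/u-\mu')_+$, and the set $\{0<f<S\}$ does not meet $\{1/u\le\mu'\}$. On that set, therefore, $1/u-\mu\ge h^2|\nabla f|^2+4/L$. Since $1/u\le L^3$ and we may assume $\mu\ge0$, we also have $h|\nabla f|\le L^2$. So $V$ shields $\Lambda$ with margin $4/L$.
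\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $h$ and let $L$ be large. In case (S$_+$) take $\mu=L^{-1/2}$. By Lemma~\ref{lem:small}, with probability $1-O(L^{-\infty})$ we have $V\ge L^{-1/4}$ on at least half of each unit cube in $\Lambda_L(0)$. The Poincar\'e inequality on these cubes gives
\[
\int h^2|\nabla\vp|^2+V\vp^2\ge c\min(h^2,L^{-1/4})\int\vp^2
\]
for $\vp$ supported in $\Lambda_L(0)$. So \eqref{eq:shield} holds with $f=f_0$ and $t=4/L$.

In the other two cases take $\mu=-L$. With probability $1-O(L^{-\infty})$ we have $|V|\le L^{1/2}$ on $\Lambda_L(0)$, and the same $f$ and $t$ work.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limits}]
Take $L=\lceil T^M\rceil$, so that $\log L$ is comparable to $|\log h|$ in both limits. Constants may now depend on $\mu$. In cases (S$_-$) and (G) we have $\mu<0$, so $\mu\le-1/L$ eventually. By \eqref{eq:holder}, with probability $1-O(L^{-\infty})$ the supremum of $|V|$ and its local H\"older seminorm of order $\alpha/3$ are at most $v=C(\log L)^2$ on $\Lambda_{2L}(0)$.

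(a) Let $\eta=(\EE V(0)-\mu)/5$, and cover $\Lambda_L(0)$ by a grid of cubes $R$ of side $\ell=\sqrt h$. By \eqref{eq:cov} and Schur's test, the covariance operator of $g$ on $L^2(R)$ has norm at most $C\ell^{d-\alpha/2}$. Apply Gaussian concentration to $\|g\|_{L^2(R)}$ or to $\int_Rg_1$. It shows that the average $\bar V$ of $V$ over $R$ is at least $\EE V(0)-\eta$, except with probability $Ce^{-c\ell^{\alpha/2}}$. Hence this holds for all $R$ with probability $1-O(L^{-\infty})$.

Let $\tilde\vp$ be $\vp$ minus its average over $R$. With norms taken in $L^2(R)$,
\[
\int_R(V-\bar V)\vp^2\ge-6v\|\vp\|\,\|\tilde\vp\|\ge-\eta\|\vp\|^2-9v^2\eta^{-1}\|\tilde\vp\|^2 .
\]
The Poincar\'e inequality gives $h^2\|\nabla\vp\|^2\ge\pi^2h\|\tilde\vp\|^2$, which absorbs the last term when $h$ is large. Summing over $R$, we get
\[
\int h^2|\nabla\vp|^2+V\vp^2\ge(\mu+3\eta)\int\vp^2 .
\]
Since $h^2|\nabla f_0|^2\le\eta$ for large $h$, the potential shields $\Lambda_L(0)$ with margin $2\eta>3/L$.

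(b) Choose $\eta>0$ with $\mu+4\eta<E_*$. Let $\mathcal C$ be the union of $\overline{Q_0}$ and the components of $\{V\le\mu+4\eta\}$ that meet it. With probability $1-O(L^{-\infty})$ we have $\mathcal C\subset\Lambda_{L/2}(0)$.

On $\partial\mathcal C$ we have $V\ge\mu+4\eta$. Indeed, a boundary point with a smaller value would have a ball around it on which $V<\mu+4\eta$. This ball would meet $\mathcal C$, and would therefore be contained in $\mathcal C$. By the H\"older bound, $V\ge\mu+3\eta$ wherever $0<\dist(\cdot,\mathcal C)\le r$, with $r=(\log L)^{-C}$. Put
\[
f=\min\big(S,\ \sqrt\eta\,h^{-1}\dist(\cdot,\mathcal C)\big).
\]
For small $h$ we have $Sh/\sqrt\eta\le r$. Then $V-\mu\ge h^2|\nabla f|^2+2\eta$ on $\{0<f<S\}$, so $V$ shields $\Lambda_L(0)$ with margin $2\eta>3/L$.
\end{proof}

We close with the limits of these results. They bound the mobility edge from below, and we prove nothing about delocalization above $\EE V(0)$ or $E_*$. The homogeneity of $F$ enters through \eqref{eq:scaling}, so potentials such as $\one_{\{g_1>0\}}$ are not covered. The power decay in \eqref{eq:cov} is what allows separated families to fit inside the next scale, and we do not know whether logarithmic decay suffices. Finally, one expects localization at all energies for speckle in dimensions one and two. Our criterion requires an actual barrier and does not reach that statement.

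\end{document}
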